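\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\ii{\mathrm{i}}
\newcommand\diag{\operatorname{diag}}
\newcommand\re{\operatorname{Re}}

\begin{document}

\begin{center}
{\bf\LARGE Smooth isometric embeddings\\ \smallskip of open surfaces into $\R^4$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{1mm}
We show that every open surface with a smooth Riemannian metric has a smooth isometric embedding into $\R^4$, which can be taken proper when the metric is complete. Nothing is assumed about topology, orientability, or curvature. In fact, such embeddings approximate any strictly short embedding in the fine $C^0$ topology. The dimension four is optimal.

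\smallskip
\noindent{\bf Keywords}\hspace*{1mm}
Riemannian surface, isometric embedding, corrugation.

\smallskip
\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{1mm}
53C42, 53A07, 58C15.
}
\end{quote}

\section{Introduction and main results}\label{sec:intro}

\noindent
A smooth ($C^\infty$) map $f\colon M\to\R^q$ on a Riemannian manifold $(M,g)$ is \emph{isometric} if its induced metric $df\cdot df$ equals $g$. It is \emph{strictly short} if $g-df\cdot df$ is positive definite.

By Nash's theorem \cite{Nash56}, every Riemannian manifold has a smooth isometric embedding into some Euclidean space. For surfaces, the general bounds of Gromov \cite{PDR} and G\"unther \cite{Gunther} give $\R^{10}$, and Gromov reached $\R^5$ for compact surfaces \cite[\S3.2.4]{PDR}. Hilbert's theorem on the hyperbolic plane \cite{Hilbert} excludes $\R^3$. Whether $\R^4$ suffices is a classical question; see \cite{GR,PDR,Gromov17} for its history.

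Several partial answers are known. Poznyak \cite{Poznyak} immersed compact discs in $\R^4$. The hyperbolic plane was embedded in $\R^6$ by Blanu\v sa \cite{Blanusa} and immersed in $\R^5$ by Rozendorn \cite{Rozendorn}. The results closest to ours are in two recent preprints: every closed surface has a smooth isometric \emph{immersion} into $\R^4$ \cite{OpenAI}, and the hyperbolic plane has a proper real analytic isometric embedding into $\R^4$ \cite{H2}. Here we answer the question, with embeddings, for all metrics on all \emph{open} surfaces, that is, connected noncompact surfaces without boundary.

\begin{theorem}\label{th:intro}
Every open Riemannian surface has a smooth isometric embedding into $\R^4$, with image in any prescribed ball. Every complete open Riemannian surface also has a proper smooth isometric embedding into $\R^4$.
\end{theorem}

There are three difficulties. Nash's implicit function theorem needs free maps, and a surface has none below dimension five. Transverse double points in $\R^4$ survive perturbation, so an isometric immersion cannot be made injective by general position. Finally, an open surface may have unbounded geometry, so no single frequency of oscillation is large enough everywhere.

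We obtain Theorem \ref{th:intro} from the following statement. It says that, for open surfaces in $\R^4$, the $C^1$ embedding theorem of Nash and Kuiper \cite{Nash54,Kuiper} holds in class $C^\infty$.

\begin{theorem}\label{th:main}
Let $(M,g)$ be an open Riemannian surface, $f\colon M\to\R^4$ a strictly short smooth embedding, and $\epsilon\colon M\to(0,\infty)$ a continuous function. Then there is a smooth isometric embedding $F\colon M\to\R^4$ with $|F-f|<\epsilon$ on $M$.
\end{theorem}

To deduce Theorem \ref{th:intro}, take an embedding $j\colon M\to\R^3$ (Theorem \ref{th:Hirsch}) and a smooth proper function $u\colon M\to[0,\infty)$. If $\phi,\psi\colon\R\to\R$ are smooth with $\phi>0$ and $\psi'>0$, then $f=(\phi(u)j,\psi(u))$ is an embedding, and
\[
 |df|\le \phi(u)|dj|+|\phi'(u)|\,|j|\,|du|+\psi'(u)|du|.
\]
Since $u$ is proper, we can choose $\phi,|\phi'|,\psi'$ so small that $f$ is strictly short and has arbitrarily small image. If $g$ is complete, we may instead take $|du|\le1/2$, by smoothing a multiple of a distance function, and $\psi(u)=u$. For small $\phi$ and $|\phi'|$ the map $f$ is then strictly short and proper. In both cases Theorem \ref{th:main}, with $\epsilon$ a small constant, gives the result.

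The proof of Theorem \ref{th:main} occupies Section \ref{sec:main}, except for a correction lemma (Lemma \ref{le:main}) established in Section \ref{sec:lemma}. After a preliminary use of Nash's $C^1$ construction, we corrugate the whole surface once, across the level curves of a function without critical points. The wavelength varies from point to point. The corrugated surface has the following properties.
\begin{itemize}
\item At the scale of the wavelength, it is close to a cylinder over a space curve with nowhere vanishing curvature.
\item Its metric error is positive and very small compared with the bending of that cylinder. Lemma \ref{le:main} removes such an error exactly.
\item It stays close to the uncorrugated surface, with small slope, and this remains true after the correction. Hence no double point appears.
\end{itemize}

The main point is to vary the wavelength without losing the first property. The normal acceleration of Nash's spiral winds once around the origin in each period, so it has to vanish somewhere during a passage to the double frequency. We use instead a normal acceleration of the form $(h^2-\frac12,h)$, whose first component is nonzero wherever the second one vanishes. The function $h$ is then free to move from $\cos\theta$ to $\cos2\theta$. The first component is also even in $h$, which takes care of nonorientable surfaces.

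\begin{remark}
Theorem \ref{th:intro} applies to compact connected surfaces with nonempty boundary, since they are contained in open ones. It fails for some closed surfaces. A positively curved surface in $\R^4$ has nowhere vanishing mean curvature vector, while an embedded projective plane has nonzero normal Euler number; cf.\ \cite{GR}. We make no assertion about real analytic embeddings.
\end{remark}

\begin{remark}
Several ingredients are borrowed. For $h=\cos\theta$ the normal velocity of our curve describes a figure eight, a shape familiar from Thurston's corrugations. Rescaling to a fixed flat model before applying a perturbation theorem is a device of Gromov \cite[\S1]{Gromov22}, who uses models with invertible linearization. The proof of Lemma \ref{le:main} combines Nash's oscillations and smoothing \cite{Nash54,Nash56} with K\"all\'en's iterative adjustment of amplitudes \cite{Kallen}. We claim no priority for correcting small metric errors in $\R^4$; compare \cite{OpenAI,H2}. We need a version that is uniform on a noncompact surface and as the slope of the corrugation tends to zero, and we prove it in full. No result of \cite{OpenAI,H2} is used.
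\end{remark}

\section{Preliminaries}\label{sec:prelim}

\noindent
We write $\ii=\sqrt{-1}$, $\D_r=\{z\in\R^2\colon |z|<r\}$, $I=dz_1^2+dz_2^2$, and $\|u\|_{C^k}=\sum_{j\le k}\sup|d^ju|$. Matrices and bilinear forms carry the operator norm. The dot product is extended to $\C^4$ bilinearly. Products of $1$-forms are symmetrized, so that
\[
 (dF\cdot dU)(v,w)=\tfrac12\big(dF(v)\cdot dU(w)+dF(w)\cdot dU(v)\big).
\]
A \emph{tensor} is a smooth symmetric $2$-tensor. The projections of $\R^4=\R^2\times\R^2$ onto its factors are $\pi_1$ and $\pi_2$.

An open surface has the homotopy type of a graph. Therefore every real vector bundle of rank two over it has a nowhere vanishing section. We also use the following facts.

\begin{theorem}[Hirsch \cite{Hirsch}]\label{th:Hirsch}
Every open surface has a smooth embedding into $\R^3$ and a smooth real function without critical points.
\end{theorem}

An embedding $f\colon M\to\R^4$ is a proper map into some open set $\Omega\subset\R^4$. If
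\begin{equation}\label{eq:eps}
 \epsilon\le\min\big\{1,\tfrac12\operatorname{dist}(f,\R^4\setminus\Omega)\big\},
\end{equation}
then every continuous map $F$ with $|F-f|<\epsilon$ is also a proper map into $\Omega$. Such an $F$ is an embedding as soon as it is an injective immersion.

The next lemma is one stage of Nash's construction \cite{Nash54}.

\begin{lemma}\label{le:Nash}
Let $f\colon M\to\R^4$ be an embedding of a surface that is strictly short for a metric $\gamma$, and let $\epsilon,\eta$ be positive continuous functions on $M$. There is a smooth embedding $f'$ with $|f'-f|<\epsilon$ and $|df'\cdot df'-\gamma|_\gamma<\eta$.
\end{lemma}

\begin{proof}
We may assume \eqref{eq:eps}. Following Nash, write $\gamma-df\cdot df=\sum_{j\ge1}\phi_j^2\,dy_j^2$. Here $y_j$ is a smooth function on a coordinate disc, $\phi_j$ is smooth with compact support in that disc, and the supports are locally finite. Put $f_0=f$ and
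\[
 f_j=f_{j-1}+\lambda_j^{-1}\phi_j\big(\cos(\lambda_jy_j)\,\xi_1+\sin(\lambda_jy_j)\,\xi_2\big),
\]
where $\xi_1,\xi_2$ is an orthonormal normal frame of $f_{j-1}$ over the disc. The induced metric increases by $\phi_j^2dy_j^2+O(1/\lambda_j)$. For large $\lambda_j$, the metric error is less than $2^{-j}\eta$, the displacement is less than $2^{-j}\epsilon$, and $f_j$ is a section of a tubular neighborhood of $f_{j-1}$, hence an embedding. The sequence is locally eventually constant. Its limit is an injective immersion with the stated bounds, and so it is an embedding.
\end{proof}

We now introduce the nondegeneracy condition and the norms used in the correction lemma.

\begin{definition}
Let $c>0$. A smooth map $G$ from a disc in $\R^2$ to $\R^4$ is \emph{$c$-bent} if, at every point,
\[
 |dG|+|d^2G|\le 1/c,\qquad |\det d(\pi_1G)|\ge c,\qquad
 |\partial_1G\wedge\partial_2G\wedge d^2G(w,w)|\ge c,
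\]
the last inequality being required for all unit vectors $w$ with $|w_1|\ge1/10$.
\end{definition}

A $C^2$-perturbation of a $c$-bent map is $c/2$-bent if its size is below a bound depending only on $c$.

\begin{definition}
Let $A_0,A_1,\ldots$ be positive integers. A \emph{scaled atlas with bounds $(A_k)$} on a surface $M$ is a family of charts $\kappa_i\colon\D_3\to M$, together with numbers $\ell_i>0$, $a_i\in(0,1]$ and matrices $O_i\in O(4)$, such that the following hold with
\[
 \Lambda_i=\ell_iO_i\diag(a_i^2,a_i^2,a_i,a_i).
\]
\begin{enumerate}[\rm({A}1)]
\item The sets $\kappa_i(\D_1)$ cover $M$. For each $i$ there are at most $A_0$ indices $j$, called the \emph{neighbors} of $i$, with $\kappa_i(\D_3)\cap\kappa_j(\D_3)\ne\varnothing$.
\item For neighbors $i,j$ we have $|\Lambda_i^{-1}\Lambda_j|\le A_0$, $\ell_ja_j\le A_0\ell_ia_i$, and $\|\kappa_j^{-1}\circ\kappa_i\|_{C^k}\le A_k$ for all $k$. At each point, the differential of $\kappa_j^{-1}\circ\kappa_i$ is within $10^{-3}$ of one of the matrices $\diag(1,\pm1)$.
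\end{enumerate}
\end{definition}

The \emph{local expressions} of a map $U\colon M\to\C^4$ and of a tensor $T$ are
\[
 U_i=\Lambda_i^{-1}U\circ\kappa_i,\qquad T_i=(\ell_ia_i)^{-2}\kappa_i^*T.
\]
We set $\|U\|_k=\sup_i\|U_i\|_{C^k}$ and $\|T\|_k=\sup_i\|T_i\|_{C^k}$. By (A2), a $C^k$ bound on one local expression gives a $C^k$ bound on the others over the overlaps. For a map $F\colon M\to\R^4$ we also use the dual expression
\[
 \widehat F_i=(\ell_ia_i)^{-2}\Lambda_i^{\mathsf T}F\circ\kappa_i
 =\ell_i^{-1}\diag(1,1,a_i^{-1},a_i^{-1})\,O_i^{-1}F\circ\kappa_i.
\]
These normalizations are chosen so that
\begin{equation}\label{eq:dual}
 (dF\cdot dU)_i=d\widehat F_i\cdot dU_i,\qquad
 \widehat U_i=B_iU_i,\quad\text{where } B_i=\diag(a_i^2,a_i^2,1,1).
\end{equation}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

\noindent
The analytic part of the argument is contained in the following lemma, which is proved in Section \ref{sec:lemma}.

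\begin{lemma}\label{le:main}
There is an integer $k_0$ such that, for every $c>0$ and every positive integer $A_*$, there is $\delta_0\in(0,1/10)$ with the following property. Let $(M,g)$ be a Riemannian surface with a scaled atlas whose bounds satisfy $A_k\le A_*$ for $k\le k_0$. Let $\omega$ be a tensor, let $F_0\colon M\to\R^4$ be smooth, and put $\Delta_0=g-dF_0\cdot dF_0$. Assume that for all $i$ and $k$:
\begin{enumerate}[\rm(I)]
\item $\widehat F_{0,i}$ is $c$-bent;
\item $\|d\widehat F_{0,i}\|_{C^k}$, $\|\omega\|_k$, and $\|\Delta_0\|_k$ are at most $A_k$;
\item $|\omega_i-I|\le1/20$ and $\|\Delta_0-\delta_0^2\omega\|_0\le\delta_0^2/20$.
\end{enumerate}
Then there is a smooth map $U\colon M\to\R^4$ such that $\|U\|_2\le1$ and $F_0+U$ is isometric.
\end{lemma}

Let $M,g,f,\epsilon$ be as in Theorem \ref{th:main}. We may assume \eqref{eq:eps}, so it suffices to find an injective isometric map within $\epsilon$ of $f$.

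\subsubsection*{Step 1: The model cylinders}
Let $\langle\cdot\rangle$ denote the mean of a $2\pi$-periodic function of $\theta$. For $\alpha,\sigma\in\R/2\pi\mathbb Z$ put
\[
 h(\theta)=\cos\alpha\,\cos(\theta+\sigma)+\sin\alpha\,\cos(2\theta+\sigma).
\]
Then $\langle h\rangle=0$ and $\langle h^2\rangle=1/2$. So there is a unique periodic $\R^2$-valued function $J$ with $\langle J\rangle=0$ and
\begin{equation}\label{eq:J}
 \partial_\theta J=(h^2-\tfrac12,\,h).
\end{equation}
The right hand side never vanishes. For $y\in\R^2$ and $|ay|<1$ let
\[
 Q(a,y)=\frac{|y|^2}{1+\sqrt{1-a^2|y|^2}},\qquad\text{so that}\quad
 1-a^2Q(a,y)=\sqrt{1-a^2|y|^2}.
\]
Consider the equation $\langle Q(a,bJ)\rangle=1$ for a number $b>0$. Its left hand side has positive $b$-derivative, and equals $b^2\langle|J|^2\rangle/2$ when $a=0$. By compactness and the implicit function theorem, there is $a_0\in(0,1)$ such that it has a unique solution $b=b(a,\alpha,\sigma)$ for $0\le a\le a_0$, and $b$ is smooth. Define the periodic function $\Gamma=(\Gamma_0,\Gamma_1,\Gamma_2)$ of $(a,\alpha,\sigma,\theta)$ by
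\[
 \partial_\theta\Gamma=\big(1-Q(a,bJ),\,bJ\big),\qquad\langle\Gamma\rangle=0.
\]
The uniqueness of $J$, $b$, and $\Gamma$ gives
\begin{align}
 \Gamma(a,\tfrac\pi2,\sigma,\theta)&=\tfrac12\,\Gamma(a,0,\sigma,2\theta),\label{eq:double}\\
 \Gamma(a,\alpha,\sigma+\pi,\theta)&=(\Gamma_0,\Gamma_1,-\Gamma_2)(a,\alpha,\sigma,\theta).\label{eq:sign}
\end{align}

Given also $\mu\in[1/2,1]$ and $\theta_0\in\R/2\pi\mathbb Z$, define the \emph{models}
\[
 \widehat X(z)=\Big((1-a^2)z_1+\frac{a^2\Gamma_0}{\mu},\ z_2,\ \frac{\Gamma_1}{\mu},\ \frac{\Gamma_2}{\mu}\Big),
 \qquad X=\diag(1,1,a,a)\,\widehat X,
\]
where $\Gamma$ is evaluated at $\theta=\theta_0+\mu z_1$. Then
\[
 \partial_1\widehat X=\big(\sqrt{1-a^2b^2|J|^2},\,0,\,bJ\big),\qquad dX\cdot dX=I.
\]
The vector $\partial_1^2\widehat X$ is nonzero by \eqref{eq:J}. It is not a multiple of $\partial_1\widehat X$, because $|\partial_1X|=1$. Thus $\partial_1\widehat X,\partial_2\widehat X,\partial_1^2\widehat X$ are linearly independent, even for $a=0$. Moreover, $d^2\widehat X(w,w)=w_1^2\,\partial_1^2\widehat X$. The parameters range over a compact set, so there is $c>0$ such that every $\widehat X$ is $2c$-bent.

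Let $R_0\ge1$ bound $|\Gamma|$ and $|bJ|$, and decrease $a_0$ so that
\begin{equation}\label{eq:a0}
 a_0\le 1/(40R_0).
\end{equation}
Fix a large integer $A_*$. Its value, found in Step 5, depends only on $k_0$ and on the family of models. Let $\delta_0$ be given by Lemma \ref{le:main} for $c$ and $A_*$.

\subsubsection*{Step 2: Preparing the embedding}
Choose a smooth function $x\colon M\to\R$ without critical points, and a smooth function $a\colon M\to(0,a_0]$ with $df\cdot df<(1-a^2)^3g$. For a metric $\gamma$ put
\[
 \mathcal S\gamma=\gamma+\big((1-a^2)^{-2}-1\big)\,\frac{dx^2}{|dx|_\gamma^2}.
\]
This operation keeps lengths along $\ker dx$ and divides lengths in the orthogonal direction by $1-a^2$. It is a fiberwise diffeomorphism of the bundle of metrics, and $\mathcal S^{-1}\gamma\ge(1-a^2)^2\gamma$. Hence $f$ is strictly short for $\mathcal S^{-1}((1-\delta_0^2a^2)g)$. By Lemma \ref{le:Nash} we may move $f$ by less than $\epsilon/2$ to an embedding, still called $f$, for which the metric $\tilde g=\mathcal S(df\cdot df)$ satisfies
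\begin{equation}\label{eq:gtilde}
 |\tilde g-(1-\delta_0^2a^2)g|_g\le\delta_0^2a^2/100.
\end{equation}
From now on, lengths, distances, and exponential maps on $M$ refer to $\tilde g$.

Let $e_1=\nabla x/|\nabla x|$ and let $e_2$ be a local unit field with $dx(e_2)=0$. The vectors $E_1=df(e_1)/(1-a^2)$ and $E_2=df(e_2)$ are orthonormal. Choose a global unit normal field $E_3$ of $f$. Let $\mathcal L$ be its orthogonal complement in the normal bundle, and let $E_4$ be a local unit section of $\mathcal L$. Finally, choose a global unit section of $\mathcal L\otimes\C$ and write it locally as $e^{\ii\sigma}E_4$. The pair $(\sigma,E_4)$, with $\sigma$ taken modulo $2\pi$, is determined up to replacement by $(\sigma+\pi,-E_4)$.

\subsubsection*{Step 3: A corrugation of variable wavelength}
Fix a smooth function $\alpha\colon\R\to[0,\pi/2]$ equal to $0$ on $(-\infty,1/3]$ and to $\pi/2$ on $[2/3,\infty)$. Let $\ell\colon M\to(0,\infty)$ be a smooth function, to be chosen in Step 4, and define $\rho\colon M\to\R$ by $2^{-\rho}=\ell\,|dx|$. For $n\in\mathbb Z$, on the open set $\{n-1/3<\rho<n+4/3\}$ put
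\begin{equation}\label{eq:F0}
 F_0=f+2^{\rho-n}\ell\,\big(a^2\Gamma_0E_1+a\Gamma_1E_3+a\Gamma_2E_4\big),
\end{equation}
where $\Gamma=\Gamma\big(a,\alpha(\rho-n),\sigma,2^nx\big)$. By \eqref{eq:sign} this does not depend on the choice of $(\sigma,E_4)$. Only sets with consecutive indices overlap, and there the two formulas agree by \eqref{eq:double}. Thus $F_0$ is a smooth map on $M$. Since the formula with $n=\lfloor\rho\rfloor$ always applies,
\begin{equation}\label{eq:close}
 |F_0-f|\le2R_0a_0\ell\le\ell/20.
\end{equation}

\subsubsection*{Step 4: Choosing the wavelength}
For $p\in M$, fix the local choices of Step 2 near $p$ and set
\[
 \kappa_p(z)=\exp_p\big(\ell(p)(z_1e_1+z_2e_2)\big),\qquad O_p=(E_1,E_2,E_3,E_4)(p)\in O(4).
\]
Let $n=\lfloor\rho(p)\rfloor$, and let $X_p,\widehat X_p$ be the models with parameters $a(p)$, $\alpha(\rho(p)-n)$, $\sigma(p)$, $\mu=2^{n-\rho(p)}$, and $\theta_0=2^nx(p)$.

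Fix a compact set in $M$, an integer $r\ge2$, and $\eta>0$. We claim that if $\ell$ has small enough $C^r$ norm on a given compact neighborhood of this set, then the following hold at all points $p$ of the set. Here \emph{close} means within $\eta$ in the $C^r$ norm.
\begin{enumerate}[\rm(a)]
\item $\kappa_p$ maps $\D_{10}$ diffeomorphically onto the ball of radius $10\ell(p)$ about $p$. On $\D_{10}$, the functions $\ell\circ\kappa_p/\ell(p)$ and $a\circ\kappa_p/a(p)$ are close to $1$, and the tensors $\ell(p)^{-2}\kappa_p^*\tilde g$ and $\ell(p)^{-2}\kappa_p^*g$ are close to their values at the origin.
\item If $q\in\kappa_p(\D_6)$, then $\kappa_p^{-1}\circ\kappa_q|_{\D_3}$ and its inverse are close to Euclidean motions with linear part $\diag(1,\pm1)$, and $O_p^{-1}O_q$ is within $\eta$ of a diagonal orthogonal matrix.
\item $\ell(p)^{-1}O_p^{-1}(F_0\circ\kappa_p-f(p))$ is close to $X_p$ on $\D_3$.
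\item If $q\in M$ and $|f(q)-f(p)|\le\ell(p)/5$, then $q\in\kappa_p(\D_1)$.
\end{enumerate}

To see this, let the $C^r$ norm of $\ell$ tend to zero. All limits below are in $C^r$ and uniform in $p$. For a fixed smooth function $u$ we have
\[
 u\circ\kappa_p\to u(p),\qquad
 \frac{u\circ\kappa_p-u(p)}{\ell(p)}\to du_p(z_1e_1+z_2e_2).
\]
For $1\le j\le r$, the derivatives of order $j$ of $\ell\circ\kappa_p$ are $O(\ell(p)^j\|\ell\|_{C^r})$, so $\ell\circ\kappa_p/\ell(p)\to1$. These facts, and the smoothness of the exponential map and of the frames, give (a) and (b). They also give $\rho\circ\kappa_p-\rho(p)\to0$. Thus \eqref{eq:F0} holds on $\kappa_p(\D_3)$ with the single index $n=\lfloor\rho(p)\rfloor$. In that formula,
\[
 2^n\big(x\circ\kappa_p-x(p)\big)-\mu z_1
 =\mu\Big(\frac{x\circ\kappa_p-x(p)}{\ell(p)|dx_p|}-z_1\Big)\to0.
\]
The other arguments of $\Gamma$, the factor $2^{\rho-n}$, and the frame differ from their values at $p$ by terms tending to zero. Also,
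\[
 \ell(p)^{-1}O_p^{-1}(f\circ\kappa_p-f(p))\to\big((1-a(p)^2)z_1,z_2,0,0\big).
\]
Since all derivatives of $\Gamma$ are bounded, (c) follows. Finally, $f$ is an embedding and $df\cdot df\ge(1-a_0^2)^2\tilde g$. Hence $\operatorname{dist}(p,q)\le2|f(p)-f(q)|$ whenever the right hand side is small, uniformly for $p$ in the compact set. This gives (d) and proves the claim.

Cover $M$ by compact sets $M_1,M_2,\ldots$ that have a locally finite family of compact neighborhoods. Apply the claim to $M_j$ with
\begin{equation}\label{eq:reta}
 r=k_0+2+j,\qquad \eta=\eta_*\,\delta_0^2\min_{M_j}a^2,
\end{equation}
where $\eta_*\in(0,10^{-3})$ is a small constant depending only on the family of models. There is a positive smooth function $\ell<\epsilon$ meeting all the resulting requirements. Indeed, take $\ell=\sum_mc_m\phi_m$, where $(\phi_m)$ is a locally finite partition of unity with compact supports. Each constant $c_m>0$ then has to satisfy only finitely many smallness conditions. Fix such an $\ell$.

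\subsubsection*{Step 5: Applying the correction lemma}
Choose a maximal family of points $p_i$ for which the balls $\kappa_{p_i}(\D_{1/3})$ are disjoint. Put $\kappa_i=\kappa_{p_i}|_{\D_3}$, $\ell_i=\ell(p_i)$, $a_i=a(p_i)$, and $O_i=O_{p_i}$.

Suppose that $\kappa_p(\D_3)$ meets $\kappa_q(\D_3)$, with $\ell(q)\le\ell(p)$. Then $q\in\kappa_p(\D_6)$, so (a) and (b) apply. In particular, the ratios $\ell(q)/\ell(p)$ and $a(q)/a(p)$ are within $10^{-3}$ of $1$. Maximality now shows that the sets $\kappa_i(\D_1)$ cover $M$. Comparing areas in $\kappa_{p_i}(\D_{10})$ bounds the number of neighbors of $i$ by an absolute constant. For neighbors $i,j$, the diagonal entries of $\Lambda_i^{-1}\Lambda_j$ are $O(1)$, and the others are $O(\eta/a_i)=O(1)$ by (b) and \eqref{eq:reta}. The transition maps are controlled up to order $r$ by (b).

By (c), the map $\widehat F_{0,i}$ equals $\widehat X_{p_i}$ up to a constant and an error of $C^r$ norm at most $\eta/a_i\le\eta_*$. This gives (I) if $\eta_*$ is small.

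Put $\omega=a^2g$, and let $g^i$ be the constant form representing $g$ at $p_i$ in the basis $e_1,e_2$. By (a), (c), and $dX\cdot dX=I$, we have in $C^{r-1}(\D_3)$
\[
 \omega_i=g^i+O(\eta),\qquad \Delta_{0,i}=a_i^{-2}(g^i-I)+O(\eta/a_i^2).
\]
The constant for each derivative depends only on its order and on the family of models. Inequality \eqref{eq:gtilde} yields
\[
 |g^i-I|\le1/50,\qquad |a_i^{-2}(g^i-I)-\delta_0^2g^i|\le\delta_0^2/50.
\]
As $\eta/a_i^2\le\eta_*\delta_0^2$, condition (III) holds if $\eta_*$ is small.

These estimates also give the bounds of order $k<r$ in (A2) and (II), with constants depending only on $k$ and on the family of models. For $k\le k_0$ this covers all charts, and it determines $A_*$ independently of $\delta_0$. For any larger $k$ it covers all but finitely many charts, by \eqref{eq:reta}. The remaining charts have finite norms because they extend to $\D_{10}$. Thus we have a scaled atlas, and all hypotheses of Lemma \ref{le:main} hold. The lemma provides a smooth isometric map $F=F_0+U$ with $\|U\|_2\le1$.

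\subsubsection*{Step 6: Injectivity}
On $\kappa_i(\D_3)$ we have $|U|\le\ell_ia_i\le2a_0\ell$. With \eqref{eq:a0} and \eqref{eq:close} this gives
\begin{equation}\label{eq:Ff}
 |F-f|\le\ell/10.
\end{equation}
In particular, $F$ is within $\epsilon$ of the embedding originally given.

The differential of $X_{p_i}$ is within $2R_0a_0$ of the inclusion $\R^2\to\R^2\times\{0\}$. Hence the differential of $\ell_i^{-1}O_i^{-1}F\circ\kappa_i$ is within $2R_0a_0+\eta_*+a_0<1/2$ of that inclusion. Since $\D_3$ is convex, $F$ is injective on each set $\kappa_i(\D_3)$.

Now let $F(p)=F(q)$, with $\ell(q)\le\ell(p)$. By \eqref{eq:Ff} we have $|f(p)-f(q)|\le\ell(p)/5$, so $q\in\kappa_p(\D_1)$ by (d). Choose $i$ with $p\in\kappa_i(\D_1)$. Then both $p$ and $q$ lie in $\kappa_i(\D_3)$, and therefore $p=q$. This proves Theorem \ref{th:main}, given Lemma \ref{le:main}.

\section{Proof of Lemma \ref{le:main}}\label{sec:lemma}

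\noindent
We construct $U$ as a series. Each term consists of oscillations that are infinitesimal bendings up to a small error, and whose quadratic effect supplies most of the missing metric. Steps 1--5 construct one term, and Step 6 sums the series.

Let $K\ge10$ be an integer and let $0<t<1$. Put
\[
 m=30K,\qquad s=t^{11/10},\qquad\tau=t^{6/5},\qquad\delta=t^K,\qquad\vartheta=t^{1/10}.
\]
Thus $\tau/s=s/t=\vartheta$ and $\vartheta^m=\delta^3$. The letter $C$ denotes constants that depend only on $c$, on $K$, on the order $k$ of the norm being estimated, and on finitely many of the bounds $A_j$. Which bounds are involved depends only on $K$ and $k$. The expression ``$t$ small'' means $t\le1/C$ for such a constant, independent of $k$.

\begin{lemma}\label{le:step}
Let $t$ be small. Suppose that a smooth map $F\colon M\to\R^4$ and a real tensor $T$ satisfy, for all $i$,
\[
 \widehat F_i\text{ is $c/2$-bent},\quad \|d\widehat F_i\|_{C^m}\le t^{-m},\quad
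 \|T\|_m\le t^{-m},\quad |\delta^{-2}T_i-I|\le1/6.
\]
Then there is a smooth map $V\colon M\to\R^4$ such that
\begin{align}
 &\|V\|_k\le C\delta\tau^{1-k}\quad\text{for all }k\ge0,\label{eq:V1}\\
 &\|2\,dF\cdot dV+dV\cdot dV-T\|_0\le C\delta^3/\tau.\label{eq:V2}
\end{align}
\end{lemma}

In the proof we use the weighted norms $|u|_k=\sum_{j\le k}s^j\sup|d^ju|$. For objects on $M$ we take the supremum over their local expressions. Since $s\le1$, these norms obey the usual estimates for products, compositions with fixed smooth functions, and changes of chart, uniformly in $s$. By (A1) and (A2) there are smooth functions $\chi_i$, compactly supported in $\kappa_i(\D_2)$, with $\sum_i\chi_i^2=1$ and with $C^k$ norms at most $C$ in every chart.

\subsubsection*{Step 1: Smoothing}
Take $\varphi\in C_c^\infty(\D_{1/2})$ with integral $1$ and with vanishing moments of orders $1,\ldots,m$. Let $\varphi_s(z)=s^{-2}\varphi(z/s)$, and put $G_i=\varphi_s*\widehat F_i$ on $\D_{5/2}$. Taylor's formula gives
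\begin{equation}\label{eq:G}
 |dG_i-d\widehat F_i|\le Cs^mt^{-m}=C\delta^3,\qquad |d^2G_i-d^2\widehat F_i|\le C\delta^3/s.
\end{equation}
So $G_i$ is $c/4$-bent for small $t$. Differentiating the kernel shows that $|dG_i|_k+|d^2G_i|_k\le C$ for every $k$.

Let $T^{(i)}$ be the tensor on $\kappa_i(\D_{5/2})$ with local expression $\varphi_s*T_i$, and put $H=\delta^{-2}\sum_i\chi_i^2T^{(i)}$. In the same way, for small $t$,
\begin{equation}\label{eq:H}
 \|\delta^2H-T\|_0\le C\delta^3,\qquad |H_i-I|\le1/5,\qquad |H|_k\le C\quad(k\ge0).
\end{equation}

\subsubsection*{Step 2: The linearized equation}
Fix $i$ and write $G=G_i$. Call a real function $\psi$ on an open subset of $\D_{5/2}$ an \emph{admissible phase} if
\[
 |\partial_2\psi|\ge\max\{1,|d\psi|/10\},\qquad \|d\psi\|_{C^k}\le C\quad(k\ge0).
\]
For a $\C^4$-valued function $Z$ put
\[
 L_\psi Z=2e^{-\ii\psi/\tau}\,dG\cdot d(Ze^{\ii\psi/\tau})
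 =2\,dG\cdot dZ+\frac{2\ii}{\tau}\,(dG\cdot Z)\,d\psi.
\]
If $Z$ is normal to $G$, then $L_\psi Z=-2\,d^2G\cdot Z$.

The unit vector $w=(\partial_2\psi,-\partial_1\psi)/|d\psi|$ spans $\ker d\psi$ and has $|w_1|\ge1/10$. Let $\xi$ be the normal component of $d^2G(w,w)$. Since $G$ is $c/4$-bent, $|\xi|\ge1/C$. A symmetric form vanishing at $(w,w)$ is divisible by $d\psi$. Therefore every complex tensor $P$ can be written uniquely as
\[
 P=\lambda\,d^2G\cdot\xi+\zeta\,d\psi,\qquad\lambda=P(w,w)/|\xi|^2,
\]
with a $1$-form $\zeta$. Let $\zeta^\sharp$ be the tangent field along $G$ with $dG\cdot\zeta^\sharp=\zeta$, and define
\[
 RP=-\frac\lambda2\,\xi-\frac{\ii\tau}2\,\zeta^\sharp,\qquad
 \mathcal DP=\ii\tau\,dG\cdot d\zeta^\sharp.
\]
Then $L_\psi RP=P-\mathcal DP$. Both $\lambda\xi$ and $\zeta^\sharp$ depend linearly and pointwise on $P$. Their coefficients are smooth functions of $(dG,d^2G,d\psi)$, which ranges in a fixed compact set. Hence
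\[
 |RP|_k\le C|P|_k,\qquad|\mathcal DP|_k\le C\vartheta|P|_{k+1},
\]
and $|RP|_k\le C\tau|P|_k$ if $P(w,w)=0$. The linear differential operator $S_\psi=R(1+\mathcal D+\cdots+\mathcal D^{m-1})$ satisfies $L_\psi S_\psi=1-\mathcal D^m$. Consequently,
\begin{equation}\label{eq:S}
 |S_\psi P|_k\le C|P|_{k+m},\qquad |L_\psi S_\psi P-P|_0\le C\delta^3|P|_m,
\end{equation}
and the first bound improves to $C\vartheta|P|_{k+m}$ if $P(w,w)=0$.

We now use the second normal direction. Let $\nu$ be the positive multiple of the vector product of $\partial_1G,\partial_2G,\xi$ for which
\begin{equation}\label{eq:nu}
 B_i\nu\cdot\nu=1.
\end{equation}
As $\nu$ is normal and $|\det d(\pi_1G)|\ge c/4$, we have $|\pi_1\nu|\le C|\pi_2\nu|$. So the normalization is nondegenerate uniformly in $a_i\in(0,1]$, and $|\nu|_k\le C$. For a real function $b$, the tensor $L_\psi(b\nu)=-2b\,d^2G\cdot\nu$ vanishes at $(w,w)$. Thus
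\[
 Z_\psi b:=b\nu-S_\psi L_\psi(b\nu)
\]
is linear in $b$ and satisfies
\begin{equation}\label{eq:Z}
 |Z_\psi b-b\nu|_k\le C\vartheta|b|_{k+m},\qquad |L_\psi Z_\psi b|_0\le C\delta^3|b|_m.
\end{equation}
Neither $S_\psi$ nor $Z_\psi$ enlarges supports.

\subsubsection*{Step 3: The phases}
Consider the pairs $\beta=(i,v)$ with $v\in\{-2,0,2\}$. Call two pairs \emph{adjacent} if their chart indices are neighbors. By (A1) and a greedy coloring, we can choose $N_\beta\in\{4,4^2,\ldots,4^{3A_0}\}$ so that distinct adjacent pairs receive distinct numbers. Define $\psi_\beta$ on $\kappa_i(\D_3)$ by
\[
 \psi_\beta\circ\kappa_i=N_\beta(z_2+vz_1).
\]
Both $\psi_\beta$ and $2\psi_\beta$ are admissible in the chart $i$. If $\gamma\ne\beta$ is adjacent to $\beta$, then $\psi=\psi_\beta\pm\psi_\gamma$ is also admissible in this chart, on the overlap. Indeed, let $N$ be the larger of $N_\beta$ and $N_\gamma$. The other is at most $N/4$, so (A2) gives $|\partial_2\psi|\ge0.7N$ and $|\partial_1\psi|\le2.6N$.

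\subsubsection*{Step 4: The amplitudes}
Every real symmetric form $P$ on $\R^2$ equals $\sum_vc_v(P)(dz_2+v\,dz_1)^2$, where
\[
 c_{\pm2}(P)=\tfrac18P_{11}\pm\tfrac14P_{12},\qquad c_0(P)=P_{22}-\tfrac14P_{11}.
\]
These coefficients are at least $1/32$ when $|P-I|\le1/4$. Let now $P$ be a real tensor on $M$ with $|P_i-I|\le1/4$ for all $i$. For $\beta=(i,v)$ set, in the chart $i$,
\[
 b_\beta=N_\beta^{-1}\chi_i\sqrt{c_v(P_i)}.
\]
Let $Z_\beta\colon M\to\C^4$ have local expression $Z_{\psi_\beta}b_\beta$ in that chart and vanish outside it. Put
\[
 Y_\beta=\ii Z_\beta\,d\psi_\beta+\tau\,dZ_\beta,\qquad
 \mathcal M(P)=\sum_\beta Y_\beta\cdot\overline{Y_\beta}.
\]
The tensor $\mathcal M(P)$ is real. By \eqref{eq:Z}, the local expression of $Y_\beta$ is $\ii b_\beta\nu\,d\psi_\beta$ plus a term that is linear in $b_\beta$ and has $|\cdot|_k$ norm at most $C\vartheta|b_\beta|_{k+m+1}$. By \eqref{eq:dual} and \eqref{eq:nu}, the leading term contributes $b_\beta^2\,d\psi_\beta^2$ to the local expression of $Y_\beta\cdot\overline{Y_\beta}$. These contributions add up to $\sum_i\chi_i^2P=P$. So $\mathcal M(P)=P+\mathcal E(P)$, where
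\begin{equation}\label{eq:E}
 |\mathcal E(P)|_k\le C\vartheta,\qquad
 |\mathcal E(P)-\mathcal E(P')|_k\le C\vartheta\,|P-P'|_{k+m+1}
\end{equation}
whenever $P,P'$ are as above and have $|\cdot|_{k+m+1}$ norms at most $C$.

Define $P^0=H$ and $P^{j+1}=H-\mathcal E(P^j)$ for $0\le j\le m$. By \eqref{eq:H}, \eqref{eq:E}, and induction on $j$, for small $t$ we have $|P^j_i-I|\le1/4$ and
\[
 |P^j|_k\le C,\qquad |P^{j+1}-P^j|_k\le C\vartheta^{j+1}\qquad(k\ge0).
\]
The smallness of $t$ is needed only for the first inequality, so it involves finitely many derivatives. From now on $Z_\beta$ and $Y_\beta$ are formed with $P=P^m$. Since $\mathcal M(P^m)-H=P^m-P^{m+1}$, we obtain
\begin{equation}\label{eq:mean}
 |Z_\beta|_k+|Y_\beta|_k\le C,\qquad\|\mathcal M(P^m)-H\|_0\le C\delta^3.
\end{equation}

\subsubsection*{Step 5: The map $V$}
Put
\[
 V'=\sqrt2\,\delta\tau\re\sum_\beta Z_\beta e^{\ii\psi_\beta/\tau},\qquad\text{so that}\quad
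 dV'=\sqrt2\,\delta\re\sum_\beta Y_\beta e^{\ii\psi_\beta/\tau}.
\]
Expanding the square gives
\begin{equation}\label{eq:square}
 dV'\cdot dV'=\delta^2\mathcal M(P^m)+\delta^2W,\qquad
 W=\re\sum_{(\Pi,\psi)}\Pi\,e^{\ii\psi/\tau}.
\end{equation}
The last sum runs over the pairs $(Y_\beta\cdot Y_\gamma,\psi_\beta+\psi_\gamma)$ with $\beta,\gamma$ adjacent, and the pairs $(Y_\beta\cdot\overline{Y_\gamma},\psi_\beta-\psi_\gamma)$ with $\beta,\gamma$ adjacent and distinct. Each $\Pi$ has compact support in the overlap of the two charts, and $|\Pi|_k\le C$. Each $\psi$ is admissible in the chart of $\beta$ by Step 3. Compute $S_\psi\Pi$ in that chart, regard it as the local expression of a map on $M$, and set
\[
 V''=-\delta^2\re\sum_{(\Pi,\psi)}(S_\psi\Pi)\,e^{\ii\psi/\tau},\qquad V=V'+V''.
\]
At most $C$ terms of these sums meet any chart. As $\tau\le s$, we get
\begin{equation}\label{eq:sizes}
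 \|V'\|_k\le C\delta\tau^{1-k},\qquad\|V''\|_k\le C\delta^2\tau^{-k}.
\end{equation}
Since $\delta\le\tau$, this proves \eqref{eq:V1}.

We compute $2\,dF\cdot dV$ term by term, each in the chart where it was constructed, using \eqref{eq:dual}. By \eqref{eq:G}, replacing $d\widehat F_i$ with $dG_i$ causes an error of at most $C\delta^4$. Hence \eqref{eq:Z} and \eqref{eq:S} give
\[
 \|2\,dF\cdot dV'\|_0\le C\delta^3,\qquad\|2\,dF\cdot dV''+\delta^2W\|_0\le C\delta^3.
\]
By \eqref{eq:sizes}, $\|2\,dV'\cdot dV''+dV''\cdot dV''\|_0\le C\delta^3/\tau$. Combining these three bounds with \eqref{eq:square}, \eqref{eq:mean}, and \eqref{eq:H} yields \eqref{eq:V2}. Lemma \ref{le:step} is proved.

\subsubsection*{Step 6: The iteration}
We construct maps $F_n$, numbers $t_n$, and integers $K_n$ with
\[
 t_{n+1}=t_n^{6/5},\qquad K_0=10,\qquad K_{n+1}\in\{K_n,K_n+1\}.
\]
Write $\delta_n=t_n^{K_n}$, $\Delta_n=g-dF_n\cdot dF_n$, and
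\[
 \Theta_n(k)=\sup_i\|d\widehat F_{n,i}\|_{C^k}+\|\Delta_n\|_k+\|\omega\|_k,\qquad
 y_n(k)=t_n^k\,\Theta_n(k).
\]
For each $K\ge10$, let $t(K)\in(0,1/2)$ be a threshold below which Lemma \ref{le:step} and the finitely many smallness requirements below hold for that value of $K$. We shall ensure that all $\Theta_n(k)$ are finite and that
\begin{enumerate}
\item[(i$_n$)] $\|F_n-F_0\|_2\le t_0-t_n$;
\item[(ii$_n$)] $\|\Delta_n-\delta_n^2\omega\|_0\le\delta_n^2/20$;
\item[(iii$_n$)] $t_n\le t(K_n)$ and $y_n(30K_n)\le1$.
\end{enumerate}

Choose $t_0\le t(10)$ so small that $3A_{300}t_0^{300}\le1$ and that $C^2$-perturbations of size $t_0$ of $c$-bent maps are $c/2$-bent. This choice involves only $c$ and $A_0,\ldots,A_{k_0}$, for an absolute integer $k_0$. We may replace these bounds by $A_*$, so $t_0$ depends only on $c$ and $A_*$. The constants in Lemma \ref{le:main} are this $k_0$ and $\delta_0=t_0^{10}$. Hypotheses (II) and (III) give the case $n=0$.

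Assume that stage $n$ has been reached. Write $t=t_n$ and $K=K_n$, so that $\tau=t_{n+1}$ and $\delta=\delta_n$. For the moment let $K_{n+1}$ be either of its two allowed values, and put $T=\Delta_n-\delta_{n+1}^2\omega$. Since $\delta_{n+1}/\delta_n\le t^2$, conditions (III) and (ii$_n$) give, for small $t$,
\[
 |\delta^{-2}T_i-I|\le\tfrac1{20}+\tfrac1{20}+2t^4\le\tfrac16.
\]
The other hypotheses of Lemma \ref{le:step} for $F_n$ and $T$ follow from (I), (i$_n$), \eqref{eq:dual}, and (iii$_n$). Let $V_n$ be the resulting map and put $F_{n+1}=F_n+V_n$.

For $k\le K/2$ we have $\delta\tau^{1-k}\le t^5$. So \eqref{eq:V1} gives, for small $t$,
\begin{equation}\label{eq:sum}
 \|V_n\|_k\le t_n-t_{n+1}\qquad(k\le K_n/2).
\end{equation}
This proves (i$_{n+1}$). By \eqref{eq:V2},
\[
 \delta_{n+1}^{-2}\,\|\Delta_{n+1}-\delta_{n+1}^2\omega\|_0
 \le Ct^{3K-\frac65-\frac{12}5(K+1)}\le Ct^2,
\]
which proves (ii$_{n+1}$) for small $t$.

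For the higher norms, use \eqref{eq:dual}, \eqref{eq:V1}, the bound $|d\widehat F_{n,i}|\le2/c$, and the standard product estimate
\[
 \|uv\|_{C^k}\le C\big(\|u\|_{C^k}\|v\|_{C^0}+\|u\|_{C^0}\|v\|_{C^k}\big)
\]
on $\D_3$. They give $\Theta_{n+1}(k)\le(1+C\delta)\Theta_n(k)+C\delta\tau^{-k}$. Multiplying by $\tau^k$, we obtain
\begin{equation}\label{eq:y}
 y_{n+1}(k)\le C_{K_n,k}\;t_n^{1/5}\big(1+y_n(k)\big)\qquad(k\ge1).
\end{equation}
The constant depends on $n$ only through $K_n$, and it is the same for both choices of $K_{n+1}$.

We now make that choice. Put $K_{n+1}=K+1$ if $t_{n+1}\le t(K+1)$ and the right hand side of \eqref{eq:y} is at most $1$ for $k=30(K+1)$. Then (iii$_{n+1}$) holds. Otherwise put $K_{n+1}=K$. In that case (iii$_{n+1}$) follows for small $t$ from (iii$_n$) and \eqref{eq:y} with $k=30K$. The induction is complete.

We claim that $K_n\to\infty$. If $K_n$ were eventually constant, then $t_n\to0$ and \eqref{eq:y} would imply that, for every $k\ge1$, the sequence $y_n(k)$ is bounded and the right hand side of \eqref{eq:y} tends to zero. Our rule would then increase $K_n$, a contradiction.

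By \eqref{eq:sum}, the series $U=\sum_nV_n$ therefore converges in every norm $\|\cdot\|_k$, and $\|U\|_2\le t_0\le1$. Thus $U$ is smooth. By (ii$_n$) we have $\Delta_n\to0$, so $F_0+U$ is isometric. This proves Lemma \ref{le:main}, and with it Theorems \ref{th:main} and \ref{th:intro}.

\end{document}
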